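\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Cc{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\Ss{\mathbb{S}}
\newcommand\Tt{\mathbb{T}}
\newcommand\Mm{\mathcal{M}}
\newcommand\Pp{\mathcal{P}}
\newcommand\Gg{\mathcal{G}}
\newcommand\Act{\mathcal{A}}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Ang}{\mathrm{Ang}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\id}{\mathrm{id}}

\title{The Calabi invariant, mean actions and linking numbers of periodic orbits in the unit disk}
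\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we prove that for every area-preserving $C^1$ diffeomorphism of the closed disk, the mean actions of the periodic orbits are dense in the interval formed by the actions of all invariant probability measures. In particular the Calabi invariant is a limit of mean actions. This answers, for the disk, a question of Hutchings and a question of Bechara Senior, Hryniewicz and Salom\~ao. The result remains true when the action is replaced by the linking number with any invariant measure. We deduce that the Calabi invariant of every $C^1$ irrational pseudo-rotation vanishes, which answers a question of Joly.
\end{abstract}

\tableofcontents

\section{Introduction}

We start with the objects that appear in our statements.

Let $\D$ be the closed unit disk and $\Ss^1$ its boundary. The form $\omega=\frac1\pi du\wedge dv$ defines a probability measure $\Leb$, and $\Diff^1_\omega(\D)$ is the group of $C^1$ diffeomorphisms of $\D$ preserving $\omega$. For $f$ in this group, $\Mm(f)$ is the set of invariant Borel probability measures, with the weak-$*$ topology, and $\Pp(f)$ is the set of periodic orbits contained in the open disk. A periodic orbit $\gamma$ carries a unique measure $\mu_\gamma\in\Mm(f)$.

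Let $\lambda$ be a primitive of $\omega$. Joly \cite{Jol} showed that $f^*\lambda-\lambda$ has a unique primitive $A_f$ whose integral vanishes for all invariant measures supported on $\Ss^1$. The \emph{action}
$$\Act_f(\mu)=\int_\D A_f\,d\mu$$
of $\mu\in\Mm(f)$ is independent of $\lambda$. The number $\Act_f(\mu_\gamma)$ is the \emph{mean action} of $\gamma$, and $\Cal_1(f)=\Act_f(\Leb)$ is Joly's extension of the Calabi invariant.

A \emph{lift} of $f$ is a pair $\ti f=(f,\ti\phi)$, where $\ti\phi:\R\to\R$ lifts $f|_{\Ss^1}$. We write $\ti\rho\in\R$ for the rotation number of $\ti\phi$. A lift determines a homotopy class of isotopies $(f_t)$ from $\id$ to $f$. For $x\neq y$, let $\Ang_{\ti f}(x,y)$ be the variation of the argument of $f_t(y)-f_t(x)$, counted in turns. For $x=y$ we use instead the vector $Df_t(x)e_1$, where $e_1=(1,0)$. The \emph{linking number} of $\mu,\nu\in\Mm(f)$ is
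$$\Lk_{\ti f}(\mu,\nu)=\lim_{n\to\infty}\frac1n\iint\Ang_{\ti f^n}(x,y)\,d\mu(x)\,d\nu(y).$$
The main identity of \cite{Jol}, which extends a theorem of Fathi \cite{Fat,GG}, reads $\Lk_{\ti f}(\Leb,\Leb)=\Cal_1(f)+\ti\rho$. More generally (see Bechara Senior \cite{Bec}, and Lemma \ref{BS} below),
\begin{equation}\label{actlink}
\Lk_{\ti f}(\mu,\Leb)=\Act_f(\mu)+\ti\rho .
\end{equation}

We study how much of these quantities is determined by the periodic orbits. The extreme case is that of an \emph{irrational pseudo-rotation}, an element of $\Diff^1_\omega(\D)$ with exactly one periodic point.

\begin{question}[Joly \cite{Jol}]\label{q1}
Does $\Cal_1$ vanish on all $C^1$ irrational pseudo-rotations?
\end{question}

Joly proved that $\Cal_1(f)=0$ when $f$ is $C^0$-rigid, that is, when $f^{n_k}\to\id$ uniformly for some $n_k\to\infty$. Pirnapasov \cite{Pir} treated $C^\infty$ pseudo-rotations. Le Calvez \cite{LeC} treated $C^1$ pseudo-rotations whose boundary map is $C^1$ conjugate to a rotation. Under the same hypothesis, Bechara Senior, Le Calvez and Pirnapasov \cite{BLP} computed the actions and linking numbers of all invariant measures. These hypotheses are not automatic: Liu, Wang and Yu \cite{LWY} constructed $C^1$ pseudo-rotations with a Denjoy boundary map, which are therefore not $C^0$-rigid.

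For general maps, Hutchings \cite{Hut16} proved that if $f$ is smooth, is a rotation near $\Ss^1$ and satisfies $\Cal_1(f)<0$, then the infimum of the mean actions is at most $\Cal_1(f)$. Pirnapasov \cite{Pir} removed the assumption that $f$ is a rotation near $\Ss^1$. This inequality led to two further questions, which we state for the disk.

\begin{question}[Hutchings, see {\cite[Question 1.1]{ACPS}}]\label{q2}
Is the closure of the set of mean actions of periodic orbits an interval?
\end{question}

\begin{question}[\cite{BHS}, see {\cite[Question 1.2]{BLP}}]\label{q3}
Does this closure contain every existing limit $\lim_n\frac1n\sum_{i<n}A_f(f^i(x))$, $x\in\D$?
\end{question}

Both answers were known to be positive for autonomous Hamiltonian flows \cite{BecT} and for the pseudo-rotations considered in \cite{BLP}. Question \ref{q2} was also settled for monotone twist maps, see \cite{ACPS}. The best general result that we know is due to Alizadeh, Cristofaro-Gardiner, Pirnapasov and Shelukhin \cite{ACPS}: if $f$ is smooth and is neither periodic nor a pseudo-rotation, the closure \emph{contains} an interval of positive length.

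Our first theorem determines this closure, in class $C^1$ and with no further hypothesis.

\begin{theorem}\label{thmA}
For every $f\in\Diff^1_\omega(\D)$ we have
$$\overline{\{\Act_f(\mu_\gamma):\gamma\in\Pp(f)\}}=\{\Act_f(\mu):\mu\in\Mm(f)\}.$$
This set is a compact interval. It contains $0$, $\Cal_1(f)$ and all the accumulation values of the Birkhoff averages of $A_f$. So Questions \ref{q2} and \ref{q3} have positive answers.
\end{theorem}

By \eqref{actlink}, this is a statement about linking with the Lebesgue measure. That measure can be replaced by any other invariant measure, even a singular one.

\begin{theorem}\label{thmB}
Let $\ti f$ be a lift of $f\in\Diff^1_\omega(\D)$. For every $\nu\in\Mm(f)$ we have
$$\overline{\{\Lk_{\ti f}(\mu_\gamma,\nu):\gamma\in\Pp(f)\}}=\{\Lk_{\ti f}(\mu,\nu):\mu\in\Mm(f)\},$$
and this set is a compact interval containing $\ti\rho$. Moreover
$$\overline{\{\Lk_{\ti f}(\mu_\gamma,\mu_{\gamma'}):\gamma,\gamma'\in\Pp(f)\}}=\{\Lk_{\ti f}(\mu,\nu):\mu,\nu\in\Mm(f)\}.$$
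\end{theorem}

If convex combinations are allowed, the approximation is uniform in $\nu$.

\begin{theorem}\label{thmC}
Let $\ti f$ be a lift of $f\in\Diff^1_\omega(\D)$, and let $\mu_\partial\in\Mm(f)$ be supported on $\Ss^1$. For every $\mu\in\Mm(f)$ and $\epsilon>0$ there is a finite convex combination $\mu'$ of $\mu_\partial$ and of measures $\mu_\gamma$, $\gamma\in\Pp(f)$, such that
$$\sup_{\nu\in\Mm(f)}|\Lk_{\ti f}(\mu,\nu)-\Lk_{\ti f}(\mu',\nu)|\leq\epsilon.$$
\end{theorem}

In general $\mu'$ cannot be chosen close to $\mu$, see Section \ref{examples}. Finally we answer Question \ref{q1}.

\begin{coro}\label{pseudo}
Every $C^1$ irrational pseudo-rotation $f$ satisfies $\Cal_1(f)=0$. Moreover $\frac1n\sum_{i<n}A_f\circ f^i$ converges uniformly to $0$, and $\Lk_{\ti f}(\mu,\nu)=\ti\rho$ for all $\mu,\nu\in\Mm(f)$.
\end{coro}

The main idea is to keep the map fixed and to vary the invariant area form. We approximate the map by smooth ones for which the given measures become smooth invariant forms. We then deform an area form close to $\mu$ in the direction of $\nu$. The periodic orbits do not move, and their actions vary linearly, at a rate given by their linking with $\nu$. The Calabi invariant varies at a rate given by the linking of $\mu$ with $\nu$. ECH capacities allow us to compare these rates, using only orbits of bounded period. A second argument, on a torus, provides the intermediate values. All the errors are bounded by universal constants, so they disappear when we apply the estimates to $f^N$ and divide by $N$.

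Several tools come from earlier work. The use of ECH asymptotics to estimate mean actions, after adding a large number of full turns, is due to Hutchings \cite{Hut16}. Disk maps are suspended to three-spheres in \cite{ABHS,Edt}. Ball packings between two graphs are used to bound periods by Edtmair and Hutchings \cite{EH}, and spectral invariants are differentiated along families by Irie \cite{Iri21}. The family of Hamiltonians of Section \ref{intermediate} is suggested by Mather's $\alpha$-function and its symplectic version \cite{MVZ}. Extensions across $\Ss^1$ appear, under stronger hypotheses, in \cite{Pir,LeC,ACPS}.

\medskip
\textbf{Organization}

Section \ref{prelim} contains the properties of linking numbers and the results that we quote. Section \ref{models} constructs extensions and smooth approximations. Sections \ref{extreme} and \ref{intermediate} prove the two main estimates, for compactly supported maps. The theorems are deduced in Section \ref{proofs}, and Section \ref{examples} gives two examples.

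\section{Preliminaries}\label{prelim}

\textbf{Conventions.} We write $z=\sqrt r\,e^{2\pi i\theta}$ with $\theta\in\Tt^1=\R/\Z$. Then $\omega=dr\wedge d\theta$, with primitive $\lambda_0=r\,d\theta$. Area forms are smooth and positive. For an area form $m$, the vector field of a Hamiltonian $H$ is given by $dH_t=m(X_t,\cdot)$. We denote by $\Gg\subset\Diff^1_\omega(\D)$ the subgroup of maps equal to the identity near $\Ss^1$. They are always lifted with $\ti\phi=\id$.

Let $g$ be a smooth diffeomorphism of $\D$, equal to the identity near $\Ss^1$, which preserves a $2$-form $d\lambda$. We denote by $A(g,\lambda)$ the primitive of $g^*\lambda-\lambda$ that vanishes near $\Ss^1$. It is linear in $\lambda$ and
\begin{equation}\label{cobound}
A(g,\lambda+du)=A(g,\lambda)+u\circ g-u.
\end{equation}
If $d\lambda$ is an area form, the theorems of Smale and Moser show that $g$ is the time-one map of the flow $(g_t)$ of a Hamiltonian $H$ compactly supported in the open disk, and then (see \cite{MS})
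\begin{equation}\label{actham}
A(g,\lambda)=\int_0^1(H_t+\lambda(X_t))\circ g_t\,dt.
\end{equation}

\textbf{Angle function.} Off the diagonal we have
\begin{equation}\label{cocycle}
\Ang_{\ti f\ti g}(x,y)=\Ang_{\ti g}(x,y)+\Ang_{\ti f}(g(x),g(y)).
\end{equation}
The angle function extends continuously to the compact connected space obtained by blowing up the diagonal, the value at a tangent direction $v$ being the variation of the argument of $Df_t(x)v$ \cite[Section 3.2]{Jol}. The values at two directions based at the same point differ by less than $1/2$. So $\Ang_{\ti f}$ is bounded, \eqref{cocycle} holds on the diagonal up to an error $1/2$, and each point of $\D\times\D$ has a neighborhood on which $\Ang_{\ti f}$ oscillates by at most $1$. A partition of unity gives a continuous function $a:\D\times\D\to\R$ with
$$|a-\Ang_{\ti f}|\leq1.$$
We call $a$ a \emph{continuous angle} for $\ti f$. Once it is chosen, we associate to a measure $\nu$ the continuous function
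$$\beta_\nu(x)=\int a(x,y)\,d\nu(y).$$
We also note that $|\Ang_h|\leq1/4$ if $h\in\Gg$ and $\|Dh-I\|_\infty<1$. Indeed $h(y)-h(x)$ then makes an acute angle with $y-x$, and $\Ang_h$ vanishes on $\Ss^1\times\Ss^1$.

\begin{lem}\label{link}
Let $\ti f=(f,\ti\phi)$ be a lift of $f\in\Diff^1_\omega(\D)$.
\begin{enumerate}
\item The function $\Lk_{\ti f}$ is well defined, symmetric and continuous on $\Mm(f)^2$, and affine in each variable. It differs from $\iint\Ang_{\ti f}\,d\mu\,d\nu$ by at most $1/2$, and equals this integral if $\mu$ or $\nu$ has no atom.
\item Let $\ti F=(f^N,\ti\phi^N-k)$ with $N\geq1$ and $k\in\Z$. If $\nu\in\Mm(f)$, $\mu'\in\Mm(f^N)$ and $\mu=\frac1N\sum_{j<N}f^j_*\mu'$, then $\Lk_{\ti F}(\mu',\nu)=N\,\Lk_{\ti f}(\mu,\nu)-k$.
\item If $\mu$ is supported on $\Ss^1$, then $\Lk_{\ti f}(\mu,\nu)=\ti\rho$ for all $\nu\in\Mm(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The numbers $u_n=\iint\Ang_{\ti f^n}\,d\mu\,d\nu$ satisfy $|u_{n+k}-u_n-u_k|\leq1/2$, with no error if the diagonal has measure zero. So $u_n/n$ converges and $|u_n-n\Lk_{\ti f}(\mu,\nu)|\leq1/2$. If $a_n$ is a continuous angle for $\ti f^n$, the continuous functions $\frac1n\iint a_n\,d\mu\,d\nu$ therefore converge uniformly to $\Lk_{\ti f}$. The other assertions are clear.

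2. The difference $\Ang_{\ti f^n}(f(x),f(y))-\Ang_{\ti f^n}(x,y)$ is bounded independently of $n$. As $f_*\nu=\nu$, the number $\Lk_{\ti f^N}(f_*^j\mu',\nu)$ is independent of $j$. It is thus equal to $\Lk_{\ti f^N}(\mu,\nu)=N\Lk_{\ti f}(\mu,\nu)$. Subtracting $k$ from the boundary lift subtracts $k$ from the angle function.

3. Let $x=e^{2\pi i\theta}$. For $y\neq x$, the vector $f_t(x)-f_t(y)$ makes an acute angle with $f_t(x)$. Hence $|\Ang_{\ti f^n}(x,y)-(\ti\phi^n(\theta)-\theta)|\leq1/2$. For $y=x$ the same bound follows by considering the direction tangent to $\Ss^1$. We divide by $n$ and integrate.
\end{proof}

\textbf{Action and angle.} Let $\xi$ be a smooth $2$-form on $\D$ which is a constant multiple of $\omega$ near $\Ss^1$. We define a $1$-form by
$$\lambda_\xi(x)=\frac1{2\pi}\int_{y\in\D}d_x\arg(x-y)\ \xi(y).$$
It is a smooth primitive of $\xi$. For compactly supported $\xi$ this comes from the fundamental solution of the Laplacian, and $\lambda_\omega=\lambda_0$ by Newton's theorem. If $\xi$ is an area form, then $\lambda_\xi$ is positive along $\Ss^1$. The total variation of $\arg(\cdot-y)$ along a round circle $c$ is at most $2\pi$, so
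\begin{equation}\label{circle}
\int_c|\lambda_\xi|\leq\int_\D|\xi|.
\end{equation}

\begin{lem}\label{BS}
Equality \eqref{actlink} holds. Moreover, if a smooth map $g\in\Gg$ preserves $\xi$, then
$$A(g,\lambda_\xi)(x)=\int_\D\Ang_g(x,y)\,\xi(y).$$
\end{lem}

\begin{proof}
Suppose that $f\in\Diff^1_\omega(\D)$ preserves $\xi$. If $\sigma$ is the segment from $x$ to $x'$ and $y\notin\sigma$, then
$$2\pi\big(\Ang_{\ti f}(x',y)-\Ang_{\ti f}(x,y)\big)=\int_{f(\sigma)}d\arg(\cdot-f(y))-\int_\sigma d\arg(\cdot-y).$$
We integrate against $\xi(y)$, using the invariance of $\xi$ and Fubini's theorem, which applies because $1/|x-y|$ is integrable. We find that $x\mapsto\int\Ang_{\ti f}(x,y)\xi(y)$ is a primitive of $f^*\lambda_\xi-\lambda_\xi$. By Lemma \ref{link}, applied to the positive and negative parts of $\xi$, its integral against an invariant probability measure on $\Ss^1$ is $\ti\rho\int\xi$. Both assertions follow.
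\end{proof}

\textbf{ECH capacities.} We endow $\Cc^2$ with $\Omega=\omega\oplus\omega$ and with the primitive $\Lambda=\lambda_0\oplus\lambda_0$. Volumes are computed with $\Omega^2/2$. A \emph{Liouville domain} is a compact symplectic $4$-manifold, possibly disconnected, whose form has a primitive with Liouville vector field pointing outward along the boundary. We write $sX$ for $X$ with its form multiplied by $s>0$. Hutchings \cite{Hut11} associates to a Liouville domain $X$ numbers $0=c_0(X)\leq c_1(X)\leq\dots$ with the following properties.
\begin{itemize}
\item[(E1)] $c_k(sX)=s\,c_k(X)$.
\item[(E2)] If $X$ embeds symplectically in the interior of $X'$, then $c_k(X)\leq c_k(X')$.
\item[(E3)] $c_k(X\sqcup X')=\max_{i+j=k}(c_i(X)+c_j(X'))$.
\item[(E4)] If $X$ is a finite disjoint union of ellipsoids, then $c_k(X)^2/k\to4\,\vol(X)$ (see also \cite{CHR}).
\item[(E5)] If $X\subset\Cc^2$ is bounded by a three-sphere, then $c_k(X)$ is a finite sum, with possible repetitions, of actions $\int\Lambda$ of closed characteristics of $\partial X$ (see \cite{Iri15} for the degenerate case).
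\end{itemize}

\textbf{An action selector on the torus.} On a two-torus with an area form, the spectral invariant of the class of a point, due to Schwarz \cite{Sch} (see also \cite{PR}), associates a number $c(H)$ to each smooth $1$-periodic Hamiltonian. With our signs it has the following properties.
\begin{itemize}
\item[(S1)] $c(H)$ is the action of a contractible $1$-periodic orbit $x$, that is, the sum of $\int_0^1H_t(x(t))dt$ and of the signed area enclosed by $x$.
\item[(S2)] $c(H)-c(H')\leq\int_0^1\max(H_t-H'_t)\,dt$.
\item[(S3)] $c(H)=\min H$ if $H$ is autonomous and $C^2$-small.
\end{itemize}

\section{Extension and smooth approximation}\label{models}

\subsection{Extension across the boundary}

The angle function is invariant under homotheties. So every statement about $\Gg$ applies as well to area-preserving maps compactly supported in the open disk of radius $2$.

\begin{lem}\label{extension}
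Let $\ti F=(F,\ti\phi)$ be a lift of $F\in\Diff^1_\omega(\D)$ with $|\ti\phi-\id|\leq2$. Then $F$ extends to an area-preserving $C^1$ diffeomorphism $\widehat F$, compactly supported in $\{|z|<2\}$, such that $\Ang_{\widehat F}=\Ang_{\ti F}$ on $\D\times\D$ and
$$|\Ang_{\widehat F}(x,y)|\leq4\qquad\text{if } |y|\leq1\leq|x|.$$
\end{lem}

\begin{proof}
Set $s=r-1$ and write $F(s,\theta)=(S,\Theta)$ near $\Ss^1$, with $\Theta(0,\cdot)=\ti\phi$. Along $s=0$ we have $S=0$ and $\partial_sS=1/\ti\phi'$. The function $w_1=\ti\phi-\id$ is $C^1$, the function $w_2=\ti\phi'\,\partial_s\Theta(0,\cdot)$ is continuous, and both are periodic. Define
$$W_0(S,\theta)=\frac12\int_{\theta-S}^{\theta+S}w_1+\frac12\int_0^S\Big(\int_{\theta-\sigma}^{\theta+\sigma}w_2\Big)d\sigma .$$
This function is $C^2$, since it is a combination of a primitive of $w_1$ and a second primitive of $w_2$ evaluated at $\theta$ and $\theta\pm S$. Along $S=0$ it satisfies $W_0=0$, $\partial_SW_0=w_1$ and $\partial_S^2W_0=w_2$. In particular $W_0$ and $\partial_\theta W_0$ are $O(S)$.

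Choose a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ near $0$, supported in $[0,\epsilon]$, with $|S\chi'(S)|\leq\epsilon$. Put $W=\chi(S)W_0$. As $\epsilon\to0$ we have, uniformly,
$$\partial_SW=\chi w_1+o(1),\qquad\partial_S\partial_\theta W=\chi w_1'+o(1).$$
Since $\min w_1'>-1$, for small $\epsilon$ we get $|\partial_SW|\leq3$ and $1+\partial_S\partial_\theta W>0$. The equations
$$s=S+\partial_\theta W(S,\theta),\qquad\Theta=\theta+\partial_SW(S,\theta)$$
then define a $C^1$ diffeomorphism $(s,\theta)\mapsto(S,\Theta)$ of $[0,\infty)\times\Tt^1$, equal to the identity for $s\geq\epsilon$. It preserves the area, because $ds\wedge d\theta$ and $dS\wedge d\Theta$ both equal $(1+\partial_S\partial_\theta W)dS\wedge d\theta$. Along $s=0$ it satisfies $S=0$, $\Theta=\ti\phi$, $\partial_sS=1/\ti\phi'$ and $\partial_s\Theta=w_2/\ti\phi'$. So it glues with $F$ into a $C^1$ diffeomorphism $\widehat F$.

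On the connected set $\{|y|\leq1\leq|x|\leq2,\ x\neq y\}$, let $e(x,y)\in(-\frac14,\frac14)$ be the angle from the vector $x$ to the vector $x-y$. The continuous function
$$(\Theta-\theta)(x)+e(\widehat F(x),\widehat F(y))-e(x,y)$$
agrees with $\Ang_{\widehat F}$ modulo $1$, and agrees with it exactly when $|x|=2$. So the two functions are equal, which gives the bound for $x\neq y$. When $|x|=1$ the same expression equals $\Ang_{\ti F}(x,y)$. On $\D\times\D$ the difference $\Ang_{\widehat F}-\Ang_{\ti F}$ is a constant integer, which is therefore zero. The bound for $x=y\in\Ss^1$ follows from the proof of Lemma \ref{link}(3).
\end{proof}

\subsection{Turning invariant measures into invariant forms}

We will close orbits by perturbations which are not $C^1$-small, but whose angle functions are universally bounded.

\begin{lem}\label{germ}
Let $U\subset\D$ be an open round disk with center $q$, let $p\in U$, and let $Z$ be a finite set containing neither $p$ nor $q$. Every germ $\varphi$ of smooth symplectic map sending $p$ to $q$ is the germ of a smooth map $h\in\Gg$, compactly supported in $U\setminus Z$, with $|\Ang_h|\leq5$ off the diagonal.
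\end{lem}

\begin{proof}
We call \emph{twist} a smooth compactly supported map
$$z\mapsto c+e^{2\pi i\vartheta(|z-c|)}(z-c),\qquad|\vartheta|\leq1/2.$$
If $x\neq y$ and $|x-c|\geq|y-c|$, then $x-y$ makes an acute angle with $x-c$, and this persists along the isotopy given by $t\vartheta$. So the angle function of a twist is bounded by $1$ off the diagonal.

If $p\neq q$, there is a circle through $p$ and $q$ in $U\setminus Z$, and a twist $h_1$ supported near this circle sends $p$ to $q$. If $p=q$ we take $h_1=\id$. Next, there are twists supported arbitrarily near $q$ and fixing $q$ whose derivative at $q$ is any given rotation (take $c=q$), or a shear of any given size (take $c$ near $q$, with $\vartheta(|q-c|)=0$ and $\vartheta'(|q-c|)$ arbitrary). By the singular value decomposition, each element of $SL_2(\R)$ is the product of a rotation, such a shear and a rotation. So there are twists $h_2,h_3,h_4$ such that $\varphi\circ(h_4h_3h_2h_1)^{-1}$ is tangent to the identity at $q$.

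This last germ has a generating function which is $O(|z-q|^3)$. Cutting it off at a small scale, we realize the germ by a map $h_5\in\Gg$ supported near $q$ and $C^1$-close to the identity. By \eqref{cocycle}, $h=h_5h_4h_3h_2h_1$ is suitable.
\end{proof}

\begin{prop}\label{approx}
Let $F\in\Gg$, with a continuous angle $a$. Let $\mu^1,\dots,\mu^k\in\Mm(F)$ give no mass to $\Ss^1$. There are smooth maps $g_n\in\Gg$ and smooth nonnegative $g_n$-invariant $2$-forms $\mu^1_n,\dots,\mu^k_n$ of mass $1$, compactly supported in the open disk, such that
\begin{enumerate}
\item $g_n\to F$ uniformly and $\mu^i_n\to\mu^i$ weakly;
\item $|\Ang_{g_n}-a|\leq7$ off the diagonal.
\end{enumerate}
Given an interior fixed point $x_0$ of $F$, we can also require each $g_n$ to be the identity near $x_0$.
\end{prop}

\begin{proof}
Each $\mu^i$ is a weak limit of finite convex combinations of ergodic measures giving no mass to $\Ss^1$. By a diagonal argument, it is enough to construct one approximation, as accurate as we wish, for finitely many distinct ergodic measures $e_j$. If $x_0$ is given, we include $\delta_{x_0}$ among them.

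Choose an interior point $x_j$ which is recurrent and generic for $e_j$. The orbits of these points are pairwise disjoint. Choose small disjoint round disks $U_j$ centered at the $x_j$. If $x_j$ is periodic, let $n_j$ be its minimal period. Otherwise choose $n_j$ such that $F^{n_j}(x_j)\in U_j$ and $\frac1{n_j}\sum_{i<n_j}\delta_{F^i(x_j)}$ is close to $e_j$. The points $F^i(x_j)$, $0\leq i<n_j$, are all distinct.

By Zehnder's theorem \cite{Zeh}, a $C^1$ symplectic diffeomorphism of a closed manifold is a $C^1$ limit of smooth ones. It follows that $F$ is a $C^1$ limit of smooth maps $F'\in\Gg$: extend $F$ by the identity to a sphere, approximate it, and cut off the generating function of the approximation in an annulus near $\Ss^1$ where $F=\id$. We take $F'$ so close to $F$ that $|\Ang_{F'}-\Ang_F|\leq1/4$ off the diagonal, that the points $F'^i(x_j)$, $0\leq i<n_j$, are distinct and close to the $F^i(x_j)$, and that $p_j=F'^{n_j}(x_j)\in U_j$.

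The set $Z=\{F'^i(x_j):0<i<n_j\}$, where $j$ also varies, contains no $x_l$. It contains no $p_l$ either, since $F'$ is injective. Lemma \ref{germ} gives $h_j$, supported in $U_j\setminus Z$, whose germ at $p_j$ is that of $F'^{-n_j}$. Let $h$ be the product of the $h_j$ and put $g=h\circ F'$. This map is uniformly close to $F$.

We compute $\Ang_h$ with an isotopy supported in $\bigcup U_j$. Two points which are not in the same $U_j$ move in disjoint convex sets, so their angle is at most $1/2$ in absolute value. Thus $|\Ang_h|\leq5$ and $|\Ang_g-a|\leq7$ off the diagonal.

Finally $g^i(x_j)=F'^i(x_j)$ for $i<n_j$, and $g^{n_j}=\id$ near $x_j$. If $\sigma_j$ is a nonnegative form of mass $1$ supported close enough to $x_j$, then $\frac1{n_j}\sum_{i<n_j}g^i_*\sigma_j$ is $g$-invariant and close to $e_j$.
\end{proof}

\section{Periodic orbits with large linking}\label{extreme}

\subsection{Varying the area form}

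The following lemma will spare us any nondegeneracy assumption.

\begin{lem}\label{lines}
Let $\mathcal L$ be a subset of the plane of affine functions on $[0,1]$, with zero one-dimensional Hausdorff measure. Let $c:[0,1]\to\R$ be Lipschitz, and suppose that for each $t$ we are given $\ell_t\in\mathcal L$ with $\ell_t(t)=c(t)$. Then $c'(t)$ is the slope of $\ell_t$ for almost every $t$.
\end{lem}

\begin{proof}
Let $S_j$ be the set of $t$ such that $|c(t')-\ell_t(t')|\geq|t'-t|/j$ whenever $|t'-t|\leq1/j$. If $c'(t)$ exists and is not the slope of $\ell_t$, then $t$ belongs to some $S_j$. For $t,t'\in S_j$ with $|t-t'|\leq1/j$ we have
$$\|\ell_{t'}-\ell_t\|_\infty\geq|c(t')-\ell_t(t')|\geq|t'-t|/j.$$
So the intersection of $S_j$ with an interval of length $1/j$ is a Lipschitz image of a subset of $\mathcal L$. It has measure zero.
\end{proof}

The essential point of the next proposition is that the bound on the period depends only on the numerical data, and not on the map or on the forms.

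\begin{prop}\label{ech}
Let $L,M>0$, $\alpha_1,\dots,\alpha_l>0$, $b_1,\dots,b_l\in[-M,M]$ and $b\in\R$ satisfy
\begin{equation}\label{hyp}
\sum_i\alpha_i(4M+b_i)>4M+b.
\end{equation}
There is an integer $d$ with the following property. Let $g$ be a smooth diffeomorphism of $\D$, equal to the identity near $\Ss^1$. Let $\lambda,\lambda'$ be smooth $1$-forms and $D_1,\dots,D_l$ disjoint closed round disks in the open disk. Assume that
\begin{enumerate}
\item $m_0=d\lambda$ and $m_1=d\lambda+d\lambda'$ are $g$-invariant area forms of mass $1$, and both give mass at least $\alpha_i$ to $D_i$;
\item the restriction of $\lambda$ to $\Ss^1$ is positive, that of $\lambda'$ is zero, and the restriction of $\lambda'$ to each $\partial D_i$ is a constant multiple of the length form;
\item the functions $A=A(g,\lambda)$ and $B=A(g,\lambda')$ satisfy $|A|\leq L$, $|B|\leq M$, and $B\circ g^{-1}\geq b_i$ on $D_i$.
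\end{enumerate}
Then $g$ has a periodic orbit of period at most $d$ on which the mean of $B$ is greater than $b$.
\end{prop}

\begin{proof}
The points near $\Ss^1$ are fixed and $B$ vanishes there, so we may assume $b\geq0$.

\medskip
\emph{Step 1: choice of $d$.} Put $\tau=4M$, $T=5L+6$ and $T'=2T+2\tau$. Let $\Pi_i$ be the product of two open disks of areas $\alpha_i$ and $\tau+b_i$. By \eqref{hyp} and Vitali's covering theorem, $\bigsqcup\Pi_i$ contains a finite disjoint union $P$ of closed balls with $\vol(P)>\tau+b$. For an integer $R\geq1$ put
$$\kappa=\frac{\tau+b}R,\qquad E=\{(z,w)\in\Cc^2:|w|^2\leq R(1-|z|^2)+T'\}.$$
The ellipsoid $E$ has volume $(R+T')^2/(2R)$, so $(e^{2\kappa}-1)\vol(E)\to\tau+b$ as $R\to\infty$. We fix $R$ such that $(e^{2\kappa}-1)\vol(E)<\vol(P)$. The volume of
$$P_j=e^{-\kappa}P\sqcup e^{-2\kappa}P\sqcup\dots\sqcup e^{-j\kappa}P$$
tends to $\vol(P)/(e^{2\kappa}-1)>\vol(E)$ as $j\to\infty$. By (E4) we can fix $j_*$ and $k_*$ with
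\begin{equation}\label{contra}
c_{k_*}(P_{j_*})>c_{k_*}(E).
\end{equation}
We take an integer $d\geq c_{k_*}(E)/R$. We now suppose that the mean of $B$ is at most $b$ on every periodic orbit of period at most $d$, and we will contradict \eqref{contra}. All Hamiltonians below are relative to $m_0$.

\medskip
\emph{Step 2: a bounded Hamiltonian for $g$.} We use the Alexander trick. The vector field $Y$ defined by $m_0(Y,\cdot)=\lambda$ points outward along $\Ss^1$. For $0<t\leq1$, its flow at time $\log t$ is an embedding $\zeta_t:\D\to\D$ with $\zeta_t^*\lambda=t\lambda$. Let $g_t$ be $\zeta_tg\zeta_t^{-1}$ on $\zeta_t(\D)$ and the identity elsewhere. The path $(g_t)$ is generated by the vector field $\frac1t(Y-(g_t)_*Y)$. Its contraction with $m_0$ is
$$\tfrac1t(g_t)_*(g_t^*\lambda-\lambda)=d(A\circ g^{-1}\circ\zeta_t^{-1}).$$
So this path has a compactly supported Hamiltonian bounded by $L$. If $K^0$ is any compactly supported Hamiltonian generating $g$, then $g_{t_0}$ is generated by $t_0K^0\circ\zeta_{t_0}^{-1}$, which is bounded by $1$ for small $t_0$. We follow this isotopy from $\id$ to $g_{t_0}$ and then the path $(g_t)_{t_0\leq t\leq1}$, each during a time $1/4$ and with speed at most $5$. We obtain a Hamiltonian $K_\theta$ generating $g$, compactly supported in $(0,\frac12)\times\mathring\D$, with $|K|<T$.

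\medskip
\emph{Step 3: a path of conjugates of $g$.} For $t\in[0,1]$, the area form $m_t=d\lambda+t\,d\lambda'$ is $g$-invariant. Define $V_t$ by $m_t(V_t,\cdot)=-\lambda'$. This field is tangent to $\Ss^1$ and its flow satisfies $\psi_t^*m_t=m_0$. The maps $G_t=\psi_t^{-1}g\psi_t$ preserve $m_0$. The path $(G_t)$ is generated by $\psi_t^*(g_*V_t-V_t)$, and
$$m_t(g_*V_t-V_t,\cdot)=\lambda'-g_*\lambda'=d(B\circ g^{-1}).$$
Hence it has the compactly supported Hamiltonian $\widehat B_t=B\circ g^{-1}\circ\psi_t$. We also have
\begin{equation}\label{affine}
A\big(G_t,\psi_t^*(\lambda+t\lambda')\big)=(A+tB)\circ\psi_t .
\end{equation}
By assumption 2, along $\partial D_i$ the field $V_t$ is inward for all $t$, tangent for all $t$, or outward for all $t$. Put $\Delta_i=D_i$ in the first two cases and $\Delta_i=\psi_1^{-1}(D_i)$ in the third. In all cases $\psi_t(\Delta_i)\subset D_i$ for every $t$. So the disks $\Delta_i$ are disjoint and
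\begin{equation}\label{disks}
m_0(\Delta_i)\geq\alpha_i,\qquad\widehat B_t\geq b_i\ \text{ on }\Delta_i\text{ for all }t\in[0,1].
\end{equation}

\emph{Step 4: a family of Liouville domains.} By Moser's theorem we identify $(\D,m_0)$ with $(\D,\omega)$, and we extend Hamiltonians by zero to $\Cc$. Let $\sigma:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ near $1$, with $0\leq\sigma'\leq3$. The Hamiltonian
$$H^t_\theta=K_\theta+t\sigma'(\theta)\widehat B_{t\sigma(\theta)},\qquad\theta\in\Tt^1,$$
has time-one map $G_t$. Define
\begin{align*}
Q^t(\theta,z)&=R(1-|z|^2)+T+t\tau+H^t_\theta(e^{-2\pi iR\theta}z),\\
X_t&=\{(z,\sqrt s\,e^{2\pi i\theta}):0\leq s\leq Q^t(\theta,z)\}\subset\Cc^2 .
\end{align*}
We have $Q^t>0$ for $|z|\leq1$, and over a neighborhood of $\{|z|\geq1\}$ the set $X_t$ coincides with an ellipsoid. So $(X_t)$ is a smooth family of compact domains bounded by three-spheres. They lie in the interior of $E$. As $Q^1\geq Q^0+M$, the domain $X_0$ lies in the interior of $X_1$.

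Write $\Omega=\omega+ds\wedge d\theta$ and $\Lambda=\lambda_0+s\,d\theta$. Away from the circle $\{w=0\}$, the characteristics of $\partial X_t$, parametrized by $\theta$, are the graphs of the trajectories of $Q^t$. The flow of $Q^t$ is that of $H^t$ followed by the rotation $e^{2\pi iR\theta}$, so its time-one map is $G_t$. By \eqref{actham}, the integral of $\Lambda$ along one turn starting at $z$ is $R+T+t\tau+A(G_t,\lambda_0)(z)$. By \eqref{cobound} and \eqref{affine}, the actions of the closed characteristics are therefore the values at $t$ of the affine functions
\begin{equation}\label{spectrum}
q(R+T+t\tau)+\sum_{i<q}(A+tB)(g^i(x)),\quad g^q(x)=x,\qquad\text{and}\qquad\frac{R+T+t\tau}R .
\end{equation}
The last one corresponds to $\{w=0\}$. The other characteristics over $\{|z|\geq1\}$ have the same actions as the fixed points near $\Ss^1$, so we may take $x$ in the open disk. The first expression is at least $qR$ and the second is at least $1$.

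Let us check that $X_t$ is a Liouville domain. Let $\xi$ be a vector field directing the characteristics, $\varphi_s$ its flow and $h=\Lambda(\xi)$. On the invariant part $\{|z|\geq1\}$ we have $h>0$. On the part $\{|z|\leq1\}$, the integral of $\Lambda$ along $q$ turns is at least $qR$ minus a constant, again by \eqref{cobound} and \eqref{affine}. So $\int_0^{s_0}h\circ\varphi_s\,ds>0$ everywhere for some large $s_0$. The function $u=\frac1{s_0}\int_0^{s_0}(s_0-s)\,h\circ\varphi_s\,ds$ satisfies
$$(\Lambda+du)(\xi)=\frac1{s_0}\int_0^{s_0}h\circ\varphi_s\,ds>0.$$
After extending $u$ to $\Cc^2$ with compact support, we obtain a primitive of $\Omega$ whose Liouville field is transverse to $\partial X_t$, and outward by Stokes' formula.

For $t',t''$ near $t$, the flow of this field at a time $O(|t'-t''|)$ sends $X_{t'}$ to a domain containing $X_{t''}$. By (E1) and (E2), the function $t\mapsto c_k(X_t)$ is Lipschitz.

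\medskip
\emph{Step 5: the capacities grow slowly.} Let $\mathcal L$ be the set of finite sums of the affine functions \eqref{spectrum}. We claim that its one-dimensional Hausdorff measure is zero. Consider the smooth map from the open disk to $\R^2$
$$\Phi_q(x)=\Big(\sum_{i<q}A(g^i(x))-\int_{[x,g^q(x)]}\lambda\ ,\ \sum_{i<q}B(g^i(x))-\int_{[x,g^q(x)]}\lambda'\Big).$$
At a fixed point of $g^q$ the two integrals vanish, and their differentials are $(g^q)^*\lambda-\lambda$ and $(g^q)^*\lambda'-\lambda'$. So $D\Phi_q=0$ there. Identify an affine function with its value at $0$ and its slope. Then $\mathcal L$ is covered by countably many translates of sets $\Phi(\{D\Phi=0\})$, where $\Phi(x_1,\dots,x_n)=\sum_j\Phi_{q_j}(x_j)$. For a $C^\infty$ map $\Phi$ such a set has Hausdorff dimension zero, by the refined Sard theorem \cite[Theorem 3.4.3]{Fed}. This proves the claim.

Let $k\leq k_*$. By (E5), for each $t$ there is $\ell_t\in\mathcal L$ with $c_k(X_t)=\ell_t(t)$. Since $c_k(X_t)\leq c_{k_*}(E)\leq dR$, only periods $q\leq d$ occur in $\ell_t$. By our assumption, a term of period $q$ has slope at most $q(\tau+b)=\kappa qR$. The term coming from $\{w=0\}$ has slope $\tau/R\leq\kappa$. Hence the slope of $\ell_t$ is at most $\kappa\,\ell_t(t)$. Lemma \ref{lines} gives $\frac d{dt}c_k(X_t)\leq\kappa\,c_k(X_t)$ almost everywhere, so
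\begin{equation}\label{slow}
c_k(X_1)\leq e^\kappa c_k(X_0)\qquad(k\leq k_*).
\end{equation}

\emph{Step 6: packing and conclusion.} Let $\phi^\theta$ be the flow of $Q^0$. The map
$$(z,\theta,s)\mapsto\big(\phi^\theta(z),\ \theta,\ s+Q^0(\theta,\phi^\theta(z))\big),\qquad z\in\D,\ 0<\theta<1,\ s>0,$$
is injective, preserves $\omega+ds\wedge d\theta$, and its image misses $X_0$. When $\sigma'(\theta)\neq0$ we have $\phi^\theta=e^{2\pi iR\theta}g$. Thus, for $z\in g^{-1}(\Delta_i)$, \eqref{disks} gives
$$(Q^1-Q^0)(\theta,\phi^\theta(z))=\tau+\sigma'(\theta)\widehat B_{\sigma(\theta)}(g(z))\geq\tau+\sigma'(\theta)b_i>0.$$
So the disjoint sets $g^{-1}(\mathring\Delta_i)\times\{0<\theta<1,\ 0<s<\tau+\sigma'(\theta)b_i\}$ embed in $\mathring X_1\setminus X_0$. Their two factors are open topological disks, of area at least $\alpha_i$ and of area $\tau+b_i$. Therefore $X_0\sqcup P$ embeds in the interior of $X_1$. With \eqref{slow} we get
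$$c_k(X_0\sqcup P)\leq e^\kappa c_k(X_0)\qquad(k\leq k_*).$$
Since $P_1=e^{-\kappa}P$ and $P_{j+1}=e^{-\kappa}(P_j\sqcup P)$, an induction using (E1) and (E3) gives $c_k(P_j)\leq c_k(X_0)$ for all $j$ and all $k\leq k_*$. As $c_{k_*}(X_0)\leq c_{k_*}(E)$, this contradicts \eqref{contra}.
\end{proof}

\subsection{The estimate for $C^1$ maps}

\begin{prop}\label{upper}
Let $F\in\Gg$, with a continuous angle $a$. Let $\mu,\nu^+,\nu^-\in\Mm(F)$ give no mass to $\Ss^1$, and put $\beta=\beta_{\nu^+}-\beta_{\nu^-}$. Then $F$ has a periodic orbit $\gamma$ such that
$$\int\beta\,d\mu_\gamma\geq\int\beta\,d\mu-50.$$
\end{prop}

\begin{proof}
Let $\epsilon>0$ be small. The Vitali--Besicovitch covering theorem gives disjoint closed round disks $D_1,\dots,D_l$ in the open disk such that $\mu(\mathring D_i)>0$, $\sum\mu(\mathring D_i)\geq1-\epsilon$, and $\beta\circ F^{-1}$ oscillates by at most $1$ on each $D_i$. Put
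$$L=\|a\|_\infty+7,\qquad M=\epsilon(\|\beta\|_\infty+24),\qquad\alpha_i=(1-3\epsilon)\mu(\mathring D_i),$$
$$b_i=\epsilon\Big(\min_{D_i}\beta\circ F^{-1}-24\Big),\qquad b=\epsilon\Big(\int\beta\,d\mu-26\Big).$$
As $\mu$ is invariant,
$$\sum_i\alpha_i(4M+b_i)\geq4M+\epsilon\Big(\int\beta\,d\mu-25\Big)-O(\epsilon^2),$$
where the implicit constant depends only on $\|\beta\|_\infty$. We fix $\epsilon$ so small that \eqref{hyp} holds, and we let $d$ be given by Proposition \ref{ech}.

Let $g_n,\mu_n,\nu_n^\pm$ be given by Proposition \ref{approx}. Consider the $g_n$-invariant forms
$$m_n^\pm=(1-2\epsilon)\mu_n+\epsilon\nu_n^\pm+\epsilon\omega,\qquad\eta_n=\nu_n^+-\nu_n^-.$$
The $m_n^\pm$ are area forms of mass $1$, and $m_n^\pm(D_i)\geq\alpha_i$ for large $n$.

On each of the circles $\Ss^1,\partial D_1,\dots,\partial D_l$, choose a function $u_n$, vanishing at some point, such that $\lambda_{\eta_n}+du_n$ is a constant multiple of the length form. By \eqref{circle} we have $|u_n|\leq4$. On $\Ss^1$ the constant is zero, because $\int\eta_n=0$. We extend $u_n$ smoothly to $\D$ with the same bound, and we put
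$$\lambda_n=\lambda_{m_n^-},\qquad\lambda_n'=\epsilon(\lambda_{\eta_n}+du_n).$$
Then $d\lambda_n=m_n^-$ and $d\lambda_n+d\lambda_n'=m_n^+$. So assumptions 1 and 2 of Proposition \ref{ech} hold for large $n$.

By Lemma \ref{BS}, $|A(g_n,\lambda_n)|\leq L$. The same lemma shows that $A(g_n,\lambda_{\eta_n})$ is within $14$ of $\int a(\cdot,y)\eta_n(y)$, which converges uniformly to $\beta$. By \eqref{cobound}, the function $B_n=A(g_n,\lambda_n')$ satisfies, for large $n$,
$$|B_n-\epsilon\beta|\leq23\,\epsilon .$$
Since $g_n^{-1}\to F^{-1}$ uniformly, assumption 3 also holds for large $n$.

Thus $g_n$ has an orbit of period at most $d$ on which the mean of $B_n$ exceeds $b$. The mean of $\beta$ on it is at least $\int\beta\,d\mu-49$. Along a subsequence the periods are constant and these orbits converge to a periodic orbit of $F$. We conclude by the continuity of $\beta$.
\end{proof}

\section{Intermediate values}\label{intermediate}

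We now show that the actions of the fixed points leave no large gap.

\begin{prop}\label{gap}
Let $g$ be a smooth diffeomorphism of $\D$, equal to the identity near $\Ss^1$ and near an interior point $x_0$. Suppose that $g$ preserves an area form $d\lambda$ of mass $1$, and put $A=A(g,\lambda)$. For every $v$ between $0$ and $A(x_0)$ there is a fixed point $y$ with $|A(y)-v|\leq2$.
\end{prop}

\begin{proof}
The values of $A$ at fixed points do not depend on the primitive, and they change sign when $g$ is inverted. By Moser's theorem we may therefore assume that $\lambda=\lambda_0$, $x_0=0$ and $A_0:=A(0)\geq0$. We may also assume $2<v<A_0-2$, since otherwise $x_0$ or a point of $\Ss^1$ is suitable.

View $g$ as a compactly supported map of the annulus $(0,1)\times\Tt^1$, with coordinates $(r,\theta)$. Let $\ti g$ be its lift to the universal cover which is the identity near $r=1$. Near $r=0$ it is the translation of $\theta$ by an integer $q$. Choose a smooth function $\chi(r)$, equal to $A_0-qr$ near $0$ and to $0$ near $1$. Its time-one map is $\phi_\chi(r,\theta)=(r,\theta-\chi'(r))$, with action function $\chi-r\chi'$. So $g'=\phi_\chi^{-1}g$ has a lift equal to the identity near both ends, and its action function vanishes near both ends. The first property implies, by the theorems of Smale and Moser, that $g'$ is symplectically isotopic to the identity with compact support. The second says that its flux is zero. Hence $g'$ is generated by a Hamiltonian $H'$ compactly supported in the open annulus \cite[Chapter 10]{MS}.

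Fix $\delta>0$ such that $H'$ vanishes and $\chi$ is affine for $r\leq2\delta$ and for $r\geq1-2\delta$. Fix an integer $p_*$ larger than the absolute value of every displacement of $\theta$ under $\ti g$, and a number $T>A_0+p_*$. For each integer $0\leq p\leq p_*$, let $\bar\chi_p$ be the continuous function on $\R/3\Z$ which equals $\chi(r)+pr$ on $[0,1]$, takes the value $T$ at $2$, and is affine on $[1,2]$ and on $[2,3]$. Then $|\bar\chi_{p+1}-\bar\chi_p|\leq1$. We round off the corners at $0$, $1$ and $2$, with monotone derivative, in intervals of radius less than $\delta/2$. If these intervals are small enough, we get smooth functions $\chi_p$ such that
\begin{itemize}
\item $|\chi_{p+1}-\chi_p|\leq3/2$;
\item for $p\geq1$, each critical point of $\chi_p$ outside $[\delta,1-\delta]$ has value at least $A_0-\frac12$.
\end{itemize}
Indeed, for $p\geq1$ the two slopes at $r=1$ are positive, so these critical values are close to $A_0$ or to $T$.

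On the torus $\R/3\Z\times\Tt^1$, with the form $dr\wedge d\theta$, let $H_p$ be the Hamiltonian which runs the isotopy of $H'$ during $[0,\frac12]$ and then that of $\chi_p$ during $[\frac12,1]$, with smooth time changes independent of $p$. By (S2),
$$|c(H_{p+1})-c(H_p)|\leq3/2.$$
The annulus $[\delta,1-\delta]\times\Tt^1$ is invariant. On it the time-one map of $H_p$ is $g$, and the lift defined by the isotopy is $\ti g$ followed by the translation of $\theta$ by $-p$. Since $\chi_p-r\chi_p'=\chi-r\chi'$ there, a contractible $1$-periodic orbit starting at a point $y$ of this annulus has action $A(y)$. For $p=p_*$ there is no such orbit. Outside the annulus, the contractible $1$-periodic orbits are critical points of $\chi_p$. So (S1) gives
$$c(H_p)\in A(\mathrm{Fix}\,g)\cup[A_0-\tfrac12,\infty)\quad(p\geq1),\qquad c(H_{p_*})\geq A_0-\tfrac12 .$$

We claim that $c(H_0)\leq0$. Put $k(r)=1-\cos\big(2\pi(r-1+\delta)/3\big)$. By (S1), $c(sk)\in\{0,2s\}$ for $s>0$. This number is continuous in $s$ and vanishes for small $s$ by (S3), so it always vanishes. As $H_0=0$ near the circle $r=1-\delta$, we have $H_0\leq sk$ for large $s$. The claim follows from (S2).

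Let $p$ be the first integer with $c(H_p)\geq v$. Then $p\geq1$ and $v\leq c(H_p)<v+\frac32<A_0-\frac12$. So $c(H_p)=A(y)$ for a fixed point $y$.
\end{proof}

\begin{coro}\label{gapC1}
Let $F\in\Gg$, with a continuous angle $a$ and an interior fixed point $x_0$. Let $\nu\in\Mm(F)$ give no mass to $\Ss^1$. For every $v$ between $0$ and $\beta_\nu(x_0)$, there is a fixed point $y$ of $F$ with $|\beta_\nu(y)-v|\leq18$.
\end{coro}

\begin{proof}
Take $g_n$ and $\nu_n$ from Proposition \ref{approx}, with $g_n=\id$ near $x_0$. Put $m_n=(1-\frac1n)\nu_n+\frac1n\omega$ and $A_n=A(g_n,\lambda_{m_n})$. By Lemma \ref{BS}, $|A_n-\beta_\nu|\leq8$ for large $n$. So $v$ is within $8$ of the segment between $0$ and $A_n(x_0)$. Proposition \ref{gap} gives a fixed point $y_n$ of $g_n$ with $|\beta_\nu(y_n)-v|\leq8+2+8$. Any accumulation point of $(y_n)$ is suitable.
\end{proof}

\section{Proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}\label{proofs}

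\subsection{Linking numbers}

Fix a lift $\ti f=(f,\ti\phi)$ and write $\Lk_1=\Lk_{\ti f}-\ti\rho$. For $N\geq1$, the lift $(f^N,\ti\phi^N-\lfloor N\ti\rho\rfloor)$ satisfies the hypothesis of Lemma \ref{extension}, because $|\ti\phi^N-\id-N\ti\rho|<1$. Let $F_N$ be the resulting extension of $f^N$. We choose a continuous angle for $F_N$ and denote by $\beta^N_\nu$ the associated functions.

Let $\nu\in\Mm(f)$, $\mu'\in\Mm(f^N)$ and $\mu=\frac1N\sum_{j<N}f^j_*\mu'$. Lemmas \ref{link} and \ref{extension} give
\begin{equation}\label{compare}
\Big|\int\beta^N_\nu\,d\mu'-N\,\Lk_1(\mu,\nu)\Big|\leq3,\qquad\qquad|\beta^N_\nu(x)|\leq5\ \text{ if }|x|\geq1.
\end{equation}
If $\mu'$ is the measure of a periodic orbit of $f^N$, then $\mu$ is the measure of a periodic orbit of $f$.

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\nu^\pm\in\Mm(f)$ and put $\Psi=\Lk_1(\cdot,\nu^+)-\Lk_1(\cdot,\nu^-)$. We first show that
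\begin{equation}\label{main}
\Psi(\mu)\leq\sup\big(\{0\}\cup\{\Psi(\mu_\gamma):\gamma\in\Pp(f)\}\big).
\end{equation}
Apply Proposition \ref{upper} to $F_N$, in the disk of radius $2$. By \eqref{compare}, we get a periodic orbit of $F_N$ on which the mean of $\beta^N_{\nu^+}-\beta^N_{\nu^-}$ is at least $N\Psi(\mu)-56$. If this orbit lies in $\{|x|\geq1\}$, then $N\Psi(\mu)\leq66$. Otherwise it is contained in some $\gamma\in\Pp(f)$, and $N\Psi(\mu)\leq N\Psi(\mu_\gamma)+62$. Letting $N\to\infty$ proves \eqref{main}.

In the Banach space of continuous functions on $\Mm(f)$, let $\mathcal C$ be the closed convex hull of $\Lk_1(\mu_\partial,\cdot)=0$ and of the functions $\Lk_1(\mu_\gamma,\cdot)$, $\gamma\in\Pp(f)$. We must show that $\Lk_1(\mu,\cdot)\in\mathcal C$. If not, the Hahn--Banach theorem gives a signed measure on $\Mm(f)$ whose value on $\Lk_1(\mu,\cdot)$ is larger than its supremum on $\mathcal C$.

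All the functions involved vanish at $\mu_\partial$. So after scaling, and adding multiples of the Dirac mass at $\mu_\partial$, we may assume that this signed measure is a difference of two probability measures. Let $\nu^+,\nu^-\in\Mm(f)$ be their barycenters. The functions are continuous and affine, so the value of the signed measure on $\Lk_1(\mu'',\cdot)$ is $\Psi(\mu'')$ for each $\mu''\in\Mm(f)$. This contradicts \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $J$ be the closure of $\{\Lk_1(\mu_\gamma,\nu):\gamma\in\Pp(f)\}$. It is not empty, since $f$ has a fixed point in the open disk by Poincar\'e recurrence and Brouwer's plane translation theorem.

Let $\gamma\in\Pp(f)$, let $x_0\in\gamma$, and let $v$ lie strictly between $0$ and $\Lk_1(\mu_\gamma,\nu)$. If $N$ is a large multiple of the period of $\gamma$, then $Nv$ lies between $0$ and $\beta^N_\nu(x_0)$, by \eqref{compare}. Corollary \ref{gapC1} gives a fixed point $y$ of $F_N$ with $|\beta^N_\nu(y)-Nv|\leq18$. When $N|v|>23$, \eqref{compare} forces $|y|<1$. The orbit $\gamma'\in\Pp(f)$ of $y$ then satisfies
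$$|\Lk_1(\mu_{\gamma'},\nu)-v|\leq21/N.$$
Thus $v\in J$. It follows that $J$ contains the segment from $0$ to each $\Lk_1(\mu_\gamma,\nu)$, so it is an interval containing $0$.

Since $J$ is closed, convex and contains $0$, Theorem \ref{thmC} shows that it contains $\{\Lk_1(\mu,\nu):\mu\in\Mm(f)\}$. This last set is compact by Lemma \ref{link}, so it equals $J$. This proves the first equality. Applying it once in each variable, and using the symmetry and continuity of $\Lk_{\ti f}$, gives the second.
\end{proof}

\subsection{Mean actions and computation of $\Cal_1$}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\nu=\Leb$ in Theorem \ref{thmB} and use \eqref{actlink}. This gives the equality, and shows that the set is a compact interval containing $0$ and $\Act_f(\Leb)=\Cal_1(f)$. If $n_k\to\infty$ and $x_k\in\D$, every weak limit of the measures $\frac1{n_k}\sum_{i<n_k}\delta_{f^i(x_k)}$ is invariant. So every accumulation value of $\frac1{n_k}\sum_{i<n_k}A_f(f^i(x_k))$ belongs to the interval.
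\end{proof}

\begin{proof}[Proof of Corollary \ref{pseudo}]
The set $\Pp(f)$ has one element. So for each $\nu$ the interval of Theorem \ref{thmB} is a single point, which must be $\ti\rho$. In the same way the interval of Theorem \ref{thmA} is $\{0\}$, and $\Cal_1(f)=0$. The end of the previous proof, where the points $x_k$ are arbitrary, gives the uniform convergence.
\end{proof}

\section{Examples}\label{examples}

We denote by $\mu_r$ the rotation-invariant probability measure on the circle $|z|^2=r$.

\subsection{Measures far from the periodic orbits}

Let $f(r,\theta)=(r,\theta+\varrho(r))$, where $\varrho$ is smooth, with the lift given by $\varrho(1)$. The acute angle argument of Lemma \ref{germ} shows that two invariant measures carried by the circles $r$ and $r'$ have linking number $\varrho(\max(r,r'))$. So the second interval of Theorem \ref{thmB} is $\varrho([0,1])$.

Suppose that $\max\varrho$ is irrational and is attained exactly on $[\frac13,\frac23]$. Then no pair of periodic orbits has linking number $\max\varrho$, so the closure is needed in Theorem \ref{thmB}. Moreover a neighborhood of the support of $\mu_{1/2}$ contains no periodic point. So for $\mu=\mu_{1/2}$, the measure $\mu'$ of Theorem \ref{thmC} cannot be weakly close to $\mu$.

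\subsection{A map which does not preserve the area}

The linking number is defined in the same way for all orientation-preserving $C^1$ diffeomorphisms of $\D$. Let $f(r,\theta)=(h(r),\theta+\varrho(r))$, where $h$ is a smooth increasing diffeomorphism of $[0,1]$ whose fixed points are $0$, $\frac12$ and $1$. Assume that $\varrho(0)=\varrho(1)=0$ and that $\varrho(\frac12)$ is irrational. The periodic points are the origin and the points of $\Ss^1$, and all their mutual linking numbers vanish. However $\Lk_{\ti f}(\mu_{1/2},\mu_{1/2})=\varrho(\frac12)\neq0$. So the preservation of the area is needed in Theorem \ref{thmB}, although $\Leb$ plays no special role in its conclusion.

\end{document}
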